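\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\dist}{{\sf d}}
\newcommand{\op}{{\rm op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title[Uniqueness in law and Crank--Nicolson approximations]
{Uniqueness in law and Crank--Nicolson finite element approximations
for stochastic heat and Cahn--Hilliard equations
with H\"older multiplicative space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic heat equation in one space dimension and the
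stochastic Cahn--Hilliard equation in up to three, with Dirichlet
conditions and a noise term $\sigma(u)\dot W$, where $\dot W$ is
space-time white noise. First, we prove uniqueness in law whenever
$\sigma$ is positive and both $\sigma$ and the nonlinearity are locally
H\"older continuous, with any exponent $\gamma>0$. For the heat equation
with a general positive $\sigma$, the earlier results known to us need
$\gamma>\frac34$. The proof rests on a dimension-free estimate of Schauder
type, in which the smoothness of a test functional is measured by the
determinant of a covariance matrix. Then, for bounded coefficients, we
show that Crank--Nicolson finite element approximations converge in law.
For the fourth order equation on an interval, without drift and with
$\sigma^2$ close to a constant, we also obtain an explicit weak order.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

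Let $k\in\{1,2\}$, let $d$ be a positive integer with $d<2k$, and let
$D=(0,1)^d$. Our model problem is to find a random field
$u:[0,\infty)\times\overline D\to\R$ with
\begin{equation}\label{model}
\begin{gathered}
u_t+(-\Delta)^k u+(-\Delta)^{k-1}f(u)=\sigma(u)\,\dot W
\quad\text{in }(0,\infty)\times D,\\
u=\Delta^{k-1}u=0\quad\text{on }(0,\infty)\times\partial D,\\
u(0,\cdot)=u_0\quad\text{in }D .
\end{gathered}
\end{equation}
Here $\dot W$ is a space-time white noise \cite{Walsh}, and $u_0$ is a
deterministic H\"older continuous function vanishing on $\partial D$.
For $k=1$ this is the stochastic heat equation. For $k=2$ we normalize
$f(0)=0$, and the choice $f(u)=u^3-u$ gives the stochastic Cahn--Hilliard
equation.

Let $A=-\Delta$ with Dirichlet conditions and $S(t)=e^{-tA^k}$. The kernel
of $S(t)$ is
\[
G_t(x,y)=\sum_{j\in{\mathbb N}^d}e^{-\lambda_jt}\varepsilon_j(x)\varepsilon_j(y),
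\qquad \lambda_j=(\pi|j|)^{2k},\qquad
\varepsilon_j(x)=\prod_{i=1}^d\sqrt2\sin(\pi j_ix_i).
\]
A \emph{weak solution} consists of a filtered probability space, a white
noise $W$ with respect to the filtration, and a continuous adapted field
$u$ such that
\begin{equation}\label{mild}
\begin{split}
u(t,x)=S(t)u_0(x)&-\int_0^t\!\!\int_D A^{k-1}G_{t-s}(x,y)\,f(u(s,y))\,dy\,ds\\
&+\int_0^t\!\!\int_D G_{t-s}(x,y)\,\sigma(u(s,y))\,W(ds,dy).
\end{split}
\end{equation}
Our basic hypothesis, which is relaxed in Theorem~\ref{main}(b), is
\begin{equation}\tag{H}\label{H}
\text{$f$ and $\sigma$ are bounded and $\gamma$-H\"older continuous
for some $\gamma\in(0,1]$,}\qquad \inf_\R\sigma>0 .
\end{equation}

\subsection{Crank--Nicolson fully discrete approximations}
Let $\tau>0$ be a time step and $t_m=m\tau$. Let ${\sf S}_h$ be
finite dimensional subspaces of the domain $\dot H^k$ of $A^{k/2}$, such
that the $\dot H^k$-distance from any fixed $v\in\dot H^k$ to ${\sf S}_h$
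tends to zero as $h\to0$. We write $(\cdot,\cdot)$ for the inner product of
$L^2(D)$ and $P_h$ for the $L^2(D)$-projection onto ${\sf S}_h$. The method
has two steps.

{\tt Step 1}: Set $U^0=P_hu_0$.

{\tt Step 2}: For $m\ge1$, determine $U^m\in{\sf S}_h$ from
\begin{equation}\label{CN}
\begin{split}
(U^m-U^{m-1},\chi)&+\tfrac\tau2\big(A^{k/2}(U^m+U^{m-1}),A^{k/2}\chi\big)
+\tau\big(f(U^{m-1}),A^{k-1}\chi\big)\\
&=\int_{t_{m-1}}^{t_m}\!\int_D\sigma(U^{m-1}(y))\,\chi(y)\,W(ds,dy)
\qquad\forall\,\chi\in{\sf S}_h .
\end{split}
\end{equation}
We put $U(t)=U^m$ for $t\in[t_m,t_{m+1})$.

\subsection{Motivation, results and references}
Zouraris \cite{Z} analyzed the Crank--Nicolson finite element method for
$k=2$, $d=1$, $f=0$ and $\sigma=1$, as a step towards the nonlinear
Cahn--Hilliard equation. With elements of degree $p\in\{2,3\}$ he obtained
strong orders almost $\frac38$ in time and $\frac p2$ in space. For additive
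noise much more is now known. There are schemes of higher order for
nonlinear equations \cite{AGK,DGK}, and convergence rates for measurable
and even distributional reaction terms \cite{BDG,GHR}. For multiplicative
white noise, the error estimates of \cite{Gy,ACQ,CH} rely on Lipschitz
continuity of $\sigma$; see \cite{DG} for a lower bound.

When $\sigma$ is only H\"older continuous, the difficulty lies in the
equation itself. Compactness yields subsequences of approximations that
converge to weak solutions, but one does not know that the limits have the
same law. In finite dimensions the theory of Stroock and Varadhan \cite{SV}
settles this for non-degenerate noise. For the heat equation the situation
is as follows.
\begin{itemize}
\item Mytnik and Perkins \cite{MP} proved pathwise uniqueness on the line
for $\gamma>\frac34$. For the degenerate coefficient $|u|^\gamma$ with
$\gamma<\frac34$, even uniqueness in law fails \cite{MMP}.
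\item Han \cite{Han} proved uniqueness in law for non-degenerate
coefficients with $\gamma>\frac34$, in an abstract setting that allows
differentiated drifts. He used the generalized couplings of \cite{KS}.
\item Duality gives uniqueness in law for special coefficients, such as
powers \cite{My} and certain $\sigma$ for which $\sigma^2$ is analytic
\cite{AT}.
\item Infinite dimensional versions of the Stroock--Varadhan method were
developed in \cite{Zam,ABGP,BP12}. The closest to our problem is that of
Bass and Perkins \cite{BP12}. It needs the noise coefficient to be a
spatially smooth functional of $u$, which excludes $\sigma(u(t,x))$.
\end{itemize}
To our knowledge, uniqueness in law for a general positive $\sigma$ with
$\gamma\le\frac34$ has remained open.

Our main result, Theorem~\ref{main}, removes the threshold for both orders
of the equation:
\begin{quote}
\emph{If $f$ and $\sigma$ are locally H\"older continuous, with any positive
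exponent, and $\sigma>0$, then weak solutions of \eqref{model} are unique in
law.}
\end{quote}
Theorem~\ref{conv} then shows that, under \eqref{H}, the approximations
\eqref{CN} converge in law to the solution. No relation between $h$ and
$\tau$ is required if $k=1$ or $f=0$; otherwise $\tau=o(h^2)$ suffices on
quasi-uniform meshes. Finally, in the setting of \cite{Z} and with
$\sigma^2$ close to a constant in $C^\gamma$, Theorem~\ref{rate} gives
\[
\big|\E\,g(U^m(x))-\E\,g(u(t_m,x))\big|
\le C\,\|g\|_{C^\gamma}\big(\tau^{\frac38}+h^{\frac p2}\big)^{\gamma-\epsilon}.
\]
This is an analogue of the estimate of Mikulevi\v cius and Platen \cite{MiP}
for diffusions. We do not prove pathwise uniqueness, nor a rate without the
closeness assumption.

The proof compares two solutions with a Gaussian field by It\^o's formula,
and then shows that a certain distance between their laws is at most half
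of itself. This plan and the subsequent localization are classical
\cite{SV,BP09}. The new ingredient is the distance, which is built on three
observations.

$\diamond$ Suppose that a test functional depends on finitely many linear
functionals of $u$. Then so does the integrand of the error term in It\^o's
formula, with one more variable $u(t,z)$. This resembles the branching in
the moment duality of \cite{AT}.

$\diamond$ Suppose that the test functional is a bounded function convolved
with a Gaussian of covariance $\Sigma$. The Gaussian dynamics increases
$\Sigma$, and the second derivatives, integrated over the location $z$ of the
noise, are bounded by a multiple of $\frac{d}{ds}\log\det\Sigma$.

$\diamond$ Against the weight $(\det\Sigma)^{-\theta}$, this bound has a time
integral that does not depend on the number of variables. H\"older
continuity of $\sigma$ pays for the weight of the new variable when $\theta$
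is small.

The paper is arranged as follows. Section~\ref{S2} fixes notation and
collects standard facts. Section~\ref{S3} contains the stability estimate
for laws, and Section~\ref{S4} deduces uniqueness from it. The fully
discrete approximations are analyzed in Section~\ref{S5}.

\section{Preliminaries}\label{S2}

The norm of $L^2(D)$ is $\|\cdot\|$. The operator and Hilbert--Schmidt norms
on this space are $\|\cdot\|_\op$ and $\|\cdot\|_{\rm HS}$. For a function
$F$ we denote by $[F]_\gamma$ its H\"older seminorm, and
$\|F\|_{C^\gamma}=\|F\|_\infty+[F]_\gamma$. We shall use the elementary bound
\begin{equation}\label{interp}
[F]_{\gamma/2}^2\le2\,\|F\|_\infty[F]_\gamma .
\end{equation}
For $R>0$, let $c_R(y)=\max\{-R,\min\{y,R\}\}$.

Fix $\beta\in(0,\frac12)$ smaller than the H\"older exponent of $u_0$. Let
$\X$ be the closure of the span of the $\varepsilon_j$ in
$C^\beta(\overline D)$. It is a separable Banach space. By odd periodic
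extension and Fej\'er summation, it contains every function that vanishes on
$\partial D$ and is H\"older continuous with an exponent larger than $\beta$.
On these extensions $S(t)$ acts by convolution with a kernel whose $L^1$ norm
is bounded in $t$. Hence $S(t)$ is a strongly continuous semigroup on $\X$.

Let $\M$ be the space of finite signed measures on $\overline D$, and write
$\la\varphi,w\ra=\int w\,d\varphi$. Integrable functions are regarded as
elements of $\M$. We set
\[
|\varphi|_*^2=\int_0^\infty\|S(s)\varphi\|^2ds
=\sum_j\frac{\la\varphi,\varepsilon_j\ra^2}{2\lambda_j},
\qquad
\omega_{z,z'}=\frac{\delta_{z'}-\delta_z}{|z-z'|^\beta},\qquad\omega_{z,z}=0 .
\]
Since $d\le2k-1$, the series $\sum_j\lambda_j^{-1+\beta/k}$ converges.
Therefore $|\varphi|_*$ is at most a constant times the total variation of
$\varphi$, and
\begin{equation}\label{particles}
\sup_{z}|\delta_z|_*+\sup_{z,z'}|\omega_{z,z'}|_*<\infty .
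\end{equation}

\subsection{Linear parabolic problems}
Let $\mu\in[0,k-1]$. An \emph{It\^o field of order $\mu$} with coefficients
$(a,b)$ is a field of the form
\begin{equation}\label{ito}
\begin{split}
X(t,x)=S(t)X(0)(x)&+\int_0^t\big(A^\mu G_{t-s}(x,\cdot),b(s)\big)\,ds\\
&+\int_0^t\!\!\int_DG_{t-s}(x,y)\,a(s,y)\,W(ds,dy),
\end{split}
\end{equation}
where $a$ and $b$ are bounded predictable fields and $X(0)$ is an $\X$-valued
random variable, measurable at time zero.

\begin{lemma}\label{tight}
An It\^o field has a version with continuous paths in $\X$. A family of It\^o
fields of the same order, with the same initial law and uniformly bounded
coefficients, is tight in $C([0,\infty);\X)$.
\end{lemma}

\begin{proof}
Let $Z=X-S(\cdot)X(0)$ and $\beta<\beta'<\frac12$. We have
\begin{gather*}
|\varepsilon_j(x)-\varepsilon_j(x')|\le C\lambda_j^{\beta'/2k}|x-x'|^{\beta'},
\qquad 1-e^{-\lambda_js}\le(\lambda_js)^{\beta'/2k},\\
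\sum_j\lambda_j^re^{-2\lambda_js}\le C_rs^{-r-d/2k}\qquad(r\ge0).
\end{gather*}
Apply the Burkholder inequality to the stochastic integral, and the
Cauchy--Schwarz inequality in $y$ to the drift. The resulting time
singularities are $s^{-(2\beta'+d)/2k}$ and $s^{-(4\mu+2\beta'+d)/4k}$, and
both are integrable. Thus, for all $n\ge2$ and $t,t'\le T$,
\begin{equation}\label{incr}
\big(\E|Z(t,x)-Z(t',x')|^n\big)^{1/n}
\le C\big(|x-x'|^{\beta'}+|t-t'|^{\beta'/2k}\big),
\end{equation}
where $C$ depends on the field only through the bounds on $a$ and $b$. Also,
$Z$ vanishes at $t=0$ and on $\partial D$. Kolmogorov's criterion and the
Arzel\`a--Ascoli theorem give both claims.
\end{proof}

\subsection{Martingale problems}
A \emph{coefficient pair} consists of two uniformly bounded maps
$V,B:\X\to L^\infty(D)$ that are continuous into $L^2(D)$, with $V$ bounded
below by a positive constant. Enumerate the $\varepsilon_j$ by the positive
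integers, and let $\Phi(w)=g((w,\varepsilon_1),\dots,(w,\varepsilon_n))$ with
$g\in C_c^\infty(\R^n)$. The generator of order $\mu$ of the pair is
\[
{\mathcal L}\Phi(w)=\sum_i\partial_ig\,
\big[-\lambda_i(w,\varepsilon_i)+(B(w),A^\mu\varepsilon_i)\big]
+\frac12\sum_{i,j}\partial_{ij}g\,(V(w)\varepsilon_i,\varepsilon_j).
\]
Both $\Phi$ and ${\mathcal L}\Phi$ are bounded and continuous on $\X$. A
solution of the martingale problem is a c\`adl\`ag $\X$-valued process $X$
for which all the processes $\Phi(X(t))-\int_0^t{\mathcal L}\Phi(X(s))\,ds$
are martingales. The next lemma is standard.

\begin{lemma}\label{MP}
{\rm(a)} The solutions of the martingale problem are the It\^o fields with
$a=V(X)^{1/2}$ and $b=B(X)$.

{\rm(b)} Let $X_n$ be It\^o fields of order $\mu$ with the same initial law
and uniformly bounded coefficients $(a_n,b_n)$. Suppose that, for every $T$,
\[
\E\int_0^T\big(\|a_n^2-V(X_n)\|+\|b_n-B(X_n)\|\big)\,dt\to0 .
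\]
Then every limit point in law of $(X_n)$ solves the martingale problem.

{\rm(c)} A solution exists for every initial law.
\end{lemma}

\begin{proof}
For an It\^o field,
\begin{equation}\label{modes}
d(X,\varepsilon_j)=\big[-\lambda_j(X,\varepsilon_j)+(b,A^\mu\varepsilon_j)\big]dt
+\int_Da\,\varepsilon_j\,W(dt,dy).
\end{equation}
It\^o's formula gives one implication in (a). It also gives (b), because
$\Phi$ and ${\mathcal L}\Phi$ are bounded and continuous.

Conversely, let $X$ solve the martingale problem. As ${\mathcal L}$ is a
second order differential operator in the Fourier coefficients, these are
continuous semimartingales. Their drifts are as in \eqref{modes} and their
brackets are $\int(V(X)\varepsilon_i,\varepsilon_j)\,dt$. In particular the
c\`adl\`ag path $X$ has no jumps. The martingale parts define a martingale
measure with intensity $V(X(t))(y)\,dy\,dt$. Integrating $V(X)^{-1/2}$
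against it produces a white noise for which \eqref{modes} holds, and
variation of constants gives \eqref{ito}.

For (c), define $X_n$ step by step, with the coefficients
$V(X_n(i/n))^{1/2}$ and $B(X_n(i/n))$ on $(\frac in,\frac{i+1}n]$. The
sequence is tight by Lemma~\ref{tight}. Since $V$ and $B$ are uniformly
continuous on compact sets, (b) applies.
\end{proof}

The \emph{stopped} martingale problem in an open set $O\subset\X$ is the same
problem for a process stopped when it, or its left limit, first leaves $O$.
It involves ${\mathcal L}\Phi$ only on $O$. The martingale problem is
\emph{well posed} if it has exactly one solution in law for each initial law.
We use three results from the book of Ethier and Kurtz \cite[Chapter 4]{EK}.
They hold on any complete separable metric space, for generators acting
between bounded continuous functions.
\begin{itemize}
\item[(E1)] (Corollary 4.3) Suppose that any two solutions with the same
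initial law have the same law at each fixed time. Then they have the same law
as processes.
\item[(E2)] (Theorem 6.1) If the martingale problem is well posed, then so is
the stopped problem in every open set.
\item[(E3)] (Theorem 6.2) Suppose that solutions exist for every initial law,
and that uniqueness holds for the stopped problem in each set of a countable
open cover. Then the martingale problem is well posed.
\end{itemize}

\subsection{Discrete operators}
Define $L_h:{\sf S}_h\to{\sf S}_h$ by
$(L_hv,\chi)=(A^{k/2}v,A^{k/2}\chi)$ for $v,\chi\in{\sf S}_h$. Put $K=A^{-k}$
and $K_h=L_h^{-1}P_h$. Then $K_hv$ is the orthogonal projection of $Kv$ onto
${\sf S}_h$ in $\dot H^k$. These projections converge strongly to the
identity, and $K:L^2(D)\to\dot H^k$ is compact. Consequently
\begin{equation}\label{ritz}
0\le(K_hv,v)\le(Kv,v),\qquad \|A^{k/2}(K_h-K)\|_\op\to0\quad\text{as }h\to0 .
\end{equation}
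The time stepping is described by
\[
{\sf R}(x)=\frac{1-x/2}{1+x/2},\qquad
r_m(\lambda)=\frac{{\sf R}(\tau\lambda)^{m-1}}{1+\tau\lambda/2},\qquad
\Q(s)=r_m(L_h)P_h\quad\text{for }s\in(t_{m-1},t_m].
\]
Summing a geometric series gives $\tau\sum_{m\ge1}r_m(\lambda)^2=1/(2\lambda)$.
As $|r_m(\lambda)|$ does not increase with $m$, we obtain
\begin{equation}\label{CNid}
\int_0^\infty\|\Q(s)v\|^2ds=\tfrac12(K_hv,v),\qquad
\lambda^{1/2}|r_m(\lambda)|\le(2t_m)^{-1/2}.
\end{equation}

\section{A stability estimate for the law of the solution}\label{S3}

Throughout this section we fix $\gamma\in(0,1]$, the exponent
$\theta=\gamma/8$, and a measurable reference variance $q:D\to[q_0,q_1]$ with
$q_0>0$. We put
\[
|\varphi|_q^2=\int_0^\infty\big(q\,S(s)\varphi,S(s)\varphi\big)\,ds
\le q_1|\varphi|_*^2 .
\]

\subsection{A family of test functionals}
For a positive definite matrix $\Sigma$, let $N_\Sigma$ be the centered
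Gaussian measure with covariance $\Sigma$, and let
$|v|_\Sigma^2=v\cdot\Sigma^{-1}v$. Let $n\ge1$ be arbitrary,
$\varphi=(\varphi_1,\dots,\varphi_n)\in\M^n$, and $\Sigma$ of size
$n\times n$. We call $(\varphi,\Sigma)$ \emph{admissible} if
\begin{equation}\label{adm}
\Sigma_{ii}+|\varphi_i|_q^2\le1,\qquad i=1,\dots,n .
\end{equation}
Hadamard's inequality then gives $\det\Sigma\le1$. A \emph{test functional of
type $(\varphi,\Sigma)$} is a map
\[
\Psi(w)=(g*N_\Sigma)(\la\varphi,w\ra),\qquad w\in\X,
\]
where $g:\R^n\to[-1,1]$ is Borel and
$\la\varphi,w\ra=(\la\varphi_i,w\ra)_{i\le n}$. For probability measures
$P,P'$ on $\X$ we define
\begin{equation}\label{defd}
\dist(P,P')=\sup\ (\det\Sigma)^\theta\,\Big|\int\Psi\,d(P-P')\Big| .
\end{equation}
The supremum runs over all $n$, all admissible pairs, and all test
functionals of that type. Note that $\dist\le2$.

If $\dist(P,P')=0$, then $P=P'$. To see this, take small multiples of the
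$\varepsilon_j$ for the $\varphi_i$, take $g$ continuous, and let
$\Sigma\to0$. The Fourier coefficients then have the same joint laws under
$P$ and $P'$, and they generate the Borel sets of $\X$.

The next two lemmas show how the determinant changes under differentiation
and under multiplication by a H\"older function. Their constants do not
depend on $n$.

\begin{lemma}\label{deriv}
Let $|g|\le1$, $v\in\R^n\setminus\{0\}$ and $r\in\{1,2\}$. There are a Borel
function $g'$ with $|g'|\le1$ and a positive definite matrix
$\Sigma'\le\Sigma$ such that
\[
\partial_v^r(g*N_\Sigma)=3\,|v|_\Sigma^r\;g'*N_{\Sigma'},
\qquad\det\Sigma'=\tfrac12\det\Sigma .
\]
\end{lemma}

\begin{proof}
Let $e=v/(\sqrt2\,|v|_\Sigma)$ and $\Sigma'=\Sigma-ee^{\sf T}$. Since
$|e|_\Sigma^2=\frac12$, the matrix $\Sigma'$ is positive definite and has the
stated determinant. With a standard normal variable $\xi$, put
$\tilde g(x)=\E\,g(x+\xi e)$. Then $g*N_\Sigma=\tilde g*N_{\Sigma'}$, and
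\[
\partial_e\tilde g(x)=\E[\,\xi\,g(x+\xi e)],\qquad
\partial_e^2\tilde g(x)=\E[(\xi^2-1)\,g(x+\xi e)] .
\]
Both expressions are bounded by $\sqrt2$. Since
$\partial_v=\sqrt2\,|v|_\Sigma\,\partial_e$, the function
$g'=\partial_v^r\tilde g/(3|v|^r_\Sigma)$ has the required properties.
\end{proof}

\begin{lemma}\label{product}
Let $\Psi$ be a test functional of admissible type $(\varphi,\Sigma)$. Let
$l\in\{1,2\}$, $\psi\in\M^l$, $F\in C^\gamma(\R^l)$, and let $\kappa\ge1$
satisfy $2|\psi_i|_q^2\le\kappa^2$ for all $i$. Then
\[
\Big|\int\Psi(w)\,F(\la\psi,w\ra)\,(P-P')(dw)\Big|
\le C_\gamma\,\kappa\,\|F\|_{C^\gamma}\,(\det\Sigma)^{-\theta}\,\dist(P,P'),
\]
where $C_\gamma\ge1$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\psi/\kappa$ and $F$ by $F(\kappa\,\cdot)$, we may assume
that $\kappa=1$. Let $s_m=2^{-m-1}$, and define
\[
F_0=F*N_{s_0I},\qquad F_m=F*N_{s_mI}-F*N_{3s_mI}\quad(m\ge1).
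\]
Then $\|F_m\|_\infty\le2\|F\|_{C^\gamma}s_m^{\gamma/2}$. The partial sums of
$\sum_mF_m*N_{s_mI}$ telescope to $F*N_{2s_mI}$, so the series converges
uniformly to $F$.

Write $\Psi=(g*N_\Sigma)(\la\varphi,\cdot\ra)$. We have
\[
(g*N_\Sigma)\otimes(F_m*N_{s_mI})=(g\otimes F_m)*N_{\Sigma\oplus s_mI}.
\]
The pair $((\varphi,\psi),\Sigma\oplus s_mI)$ is admissible, because
$s_m\le\frac12$ and $|\psi_i|_q^2\le\frac12$. Its determinant is at least
$s_m^2\det\Sigma$. By \eqref{defd}, the $m$-th term contributes at most
\[
2\|F\|_{C^\gamma}\,s_m^{\gamma/2-2\theta}(\det\Sigma)^{-\theta}\,\dist(P,P').
\]
The claim follows with $C_\gamma=2\sum_ms_m^{\gamma/4}$.
\end{proof}

\subsection{The estimate}
By \eqref{particles} we can choose $\kappa\ge1$, depending only on $q_1$, $k$
and $d$, with $2|\delta_z|_q^2\le\kappa^2$ for all $z$. Set
\begin{equation}\label{cstar}
c_*=\frac{q_0\,\theta}{12\,C_\gamma\,\kappa}.
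\end{equation}
We consider coefficient pairs of the form
\begin{equation}\label{pair}
\begin{split}
V(w)(z)&=q(z)+\varrho(z,w(z)),\\
B(w)(z)&=\int_{\overline D}F_{z,z'}\big(w(z),\la\omega_{z,z'},w\ra\big)\,{\sf m}(z,dz').
\end{split}
\end{equation}
Here $\varrho$ and $F$ are jointly measurable, ${\sf m}$ is a kernel of
nonnegative measures, and
\begin{equation}\label{small}
\sup_z\|\varrho(z,\cdot)\|_{C^\gamma}\le c_*,\qquad
N_B:=\sup_{z,z'}\|F_{z,z'}\|_{C^\gamma}\cdot\sup_z{\sf m}(z,\overline D)<\infty .
\end{equation}
Only $\varrho$ is required to be small.

\begin{theorem}\label{stab}
Assume \eqref{pair} and \eqref{small}, and let $\mu\in[0,k-1]$ satisfy
$\mu<k/2$. There is $T_*>0$, equal to $\infty$ if $N_B=0$, with the following
property. Let $X$ and $X'$ be It\^o fields of order $\mu$ with the same
initial law and with coefficients $(a,B(X))$ and $(a',B(X'))$. Denote their
laws at time $t$ by $P_t$ and $P_t'$. Then, for every finite $T\le T_*$,
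\[
\sup_{t\le T}\dist(P_t,P_t')\le\frac{3\,\eta}{q_0\,\theta},
\]
where
\[
\eta=\sup_{t\le T,\,z\in D}\Big(\E\big|a^2(t,z)-V(X(t))(z)\big|
+\E\big|a'^2(t,z)-V(X'(t))(z)\big|\Big).
\]
\end{theorem}

\begin{proof}
Let $\dist_*=\sup_{t\le T}\dist(P_t,P'_t)$, so that $\dist_*\le2$. Fix
$t\le T$ and a test functional $\Psi=(g*N_\Sigma)(\la\varphi,\cdot\ra)$ of
admissible type $(\varphi,\Sigma)$.

\medskip
\textbullet\ {\tt It\^o's formula.}
For $s>0$ and $z\in D$, define vectors in $\R^n$ by
\[
v_s(z)=\big((S(s)\varphi_i)(z)\big)_{i\le n},\qquad
y_s(z)=\big((A^\mu S(s)\varphi_i)(z)\big)_{i\le n},
\]
and put
\[
\Sigma_s=\Sigma+\int_0^s\!\!\int_Dq(z)\,v_r(z)v_r(z)^{\sf T}dz\,dr,\qquad
g_s=g*N_{\Sigma_s},\qquad \ell(s)=\log\det\Sigma_s .
\]
The left side of \eqref{adm} is the same for $(S(s)\varphi,\Sigma_s)$ as for
$(\varphi,\Sigma)$. Hence $(S(s)\varphi,\Sigma_s)$ is admissible, and
$\ell(s)\le0$. Jacobi's formula gives
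\begin{equation}\label{jacobi}
\ell'(s)=\tr\big(\Sigma_s^{-1}\dot\Sigma_s\big)
=\int_Dq(z)\,|v_s(z)|^2_{\Sigma_s}dz
\ge q_0\int_D|v_s(z)|_{\Sigma_s}^2dz .
\end{equation}

Write $b=B(X)$. By \eqref{ito} and the semigroup property, the process
$Y_r=\la S(t-r)\varphi,X(r)\ra$, $0\le r\le t$, is a continuous
semimartingale with
\[
dY_r=\int_Dy_{t-r}(z)\,b(r,z)\,dz\,dr+\int_Dv_{t-r}(z)\,a(r,z)\,W(dr,dz).
\]
These integrals exist because $|\varphi_i|_*<\infty$ and
$\|A^\mu S(s)\varphi_i\|\le Cs^{-1/2-\mu/k}|\varphi_i|_*$. Since
$\Sigma_s\ge\Sigma>0$, the functions $g_s$ have bounded derivatives of all
orders, and
\[
\partial_sg_s=\tfrac12\int_Dq(z)\,\partial^2_{v_s(z)}g_s\,dz .
\]
Apply It\^o's formula to $g_{t-r}(Y_r)$, take expectations, and substitute
$s=t-r$. This yields
\begin{equation}\label{duhamel}
\begin{split}
\E\Psi(X(t))={}&\E\,g_t\big(\la S(t)\varphi,X(0)\ra\big)\\
&+\frac12\int_0^t\!\!\int_D\E\Big[\big(a^2(t-s,z)-q(z)\big)\,
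\partial^2_{v_s(z)}g_s(Y_{t-s})\Big]dz\,ds\\
&+\int_0^t\!\!\int_D\E\Big[b(t-s,z)\,\partial_{y_s(z)}g_s(Y_{t-s})\Big]dz\,ds ,
\end{split}
\end{equation}
where $Y_{t-s}=\la S(s)\varphi,X(t-s)\ra$.

Subtract the same identity for $X'$. The first terms cancel. In the second
terms we write $a^2-q=\varrho(z,X)+(a^2-V(X))$, and similarly for $X'$. Thus
\[
\E\Psi(X(t))-\E\Psi(X'(t))=I_1+I_2+I_3,
\]
where $I_1$ comes from $\varrho$, $I_2$ from the drift, and $I_3$ from
$a^2-V(X)$ and $a'^2-V(X')$.

\medskip
\textbullet\ {\tt The term $I_1$.}
Fix $(s,z)$ with $v_s(z)\ne0$. By Lemma~\ref{deriv}, the map
$w\mapsto\partial^2_{v_s(z)}g_s(\la S(s)\varphi,w\ra)$ equals
$3|v_s(z)|^2_{\Sigma_s}$ times a test functional. The type of this functional
is admissible, with determinant $\frac12e^{\ell(s)}$. Apply
Lemma~\ref{product} with $\psi=\delta_z$ and $F=\varrho(z,\cdot)$ to the laws
$P_{t-s}$ and $P'_{t-s}$. Using $2^\theta\le2$, \eqref{jacobi} and
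\eqref{cstar}, we find
\begin{equation}\label{I1}
\begin{split}
|I_1|&\le3C_\gamma\kappa c_*\,\dist_*\int_0^te^{-\theta\ell(s)}
\int_D|v_s(z)|_{\Sigma_s}^2dz\,ds\\
&\le\frac{3C_\gamma\kappa c_*}{q_0}\,\dist_*\int_0^te^{-\theta\ell(s)}\ell'(s)\,ds
\le\frac14\,\dist_*\,e^{-\theta\ell(0)} .
\end{split}
\end{equation}

\medskip
\textbullet\ {\tt The term $I_2$.}
We use Lemma~\ref{deriv} with $r=1$, and Lemma~\ref{product} with
$\psi=(\delta_z,\omega_{z,z'})$ and $F=F_{z,z'}$. In view of
\eqref{particles}, integration against ${\sf m}(z,dz')$ gives
\begin{equation}\label{I2a}
|I_2|\le C\,N_B\,\dist_*\int_0^te^{-\theta\ell(s)}\int_D|y_s(z)|_{\Sigma_s}dz\,ds,
\end{equation}
with $C$ independent of $\Psi$ and of the two fields.

For $x>0$ we have $2x^{1+2\mu/k}\le2x+2x^2\le e^{2x}-1$. With $x=\lambda s$
this reads
\[
\lambda^{2\mu/k}e^{-2\lambda s}\le s^{-1-2\mu/k}\int_0^se^{-2\lambda r}dr .
\]
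Expanding each linear combination of the $\varphi_i$ in the eigenfunctions,
we obtain the inequality of quadratic forms
\[
\int_Dy_sy_s^{\sf T}dz
\le s^{-1-2\mu/k}\int_0^s\!\!\int_Dv_rv_r^{\sf T}dz\,dr
\le q_0^{-1}s^{-1-2\mu/k}(\Sigma_s-\Sigma).
\]
Let $x_1,\dots,x_n$ be the eigenvalues of
$\Sigma_s^{-1/2}\Sigma\,\Sigma_s^{-1/2}$. Then
\[
\tr\big(\Sigma_s^{-1}(\Sigma_s-\Sigma)\big)=\sum_i(1-x_i)
\le-\sum_i\log x_i=\ell(s)-\ell(0).
\]
As $D$ has measure one, the Cauchy--Schwarz inequality gives
\[
\int_D|y_s(z)|_{\Sigma_s}dz\le q_0^{-1/2}s^{-1/2-\mu/k}\big(\ell(s)-\ell(0)\big)^{1/2}.
\]
Insert this in \eqref{I2a} and use $x^{1/2}e^{-\theta x}\le\theta^{-1/2}$ for
$x\ge0$. Since $\mu<k/2$, we get
\begin{equation}\label{I2}
|I_2|\le\frac{C\,N_B\,T^{1/2-\mu/k}}{(q_0\theta)^{1/2}\,(1/2-\mu/k)}\,
\dist_*\,e^{-\theta\ell(0)}\le\frac14\,\dist_*\,e^{-\theta\ell(0)}
\end{equation}
for $T\le T_*$. The last inequality defines $T_*$.

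\medskip
\textbullet\ {\tt The term $I_3$.}
Lemma~\ref{deriv} gives $|\partial^2_{v_s(z)}g_s|\le3|v_s(z)|_{\Sigma_s}^2$.
By \eqref{jacobi} and $\ell(t)\le0$,
\begin{equation}\label{I3}
|I_3|\le\frac{3\eta}{2q_0}\big(\ell(t)-\ell(0)\big)
\le\frac{3\eta}{2q_0\theta}\,e^{-\theta\ell(0)} .
\end{equation}

\medskip
Add \eqref{I1}, \eqref{I2} and \eqref{I3}, and multiply by
$e^{\theta\ell(0)}=(\det\Sigma)^\theta$. Taking the supremum over $\Psi$ and
$t$, we arrive at $\dist_*\le\frac12\dist_*+3\eta/(2q_0\theta)$. Since
$\dist_*$ is finite, the theorem follows.
\end{proof}

\section{Uniqueness in law}\label{S4}

\subsection{An auxiliary problem}
We first treat the coefficient pairs of the previous section. Then we show
that the model problem has this form near every point of $\X$.

\begin{proposition}\label{aux}
Under the assumptions of Theorem~\ref{stab}, the martingale problem of order
$\mu$ for $(V,B)$ is well posed.
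\end{proposition}

\begin{proof}
The maps in \eqref{pair} are bounded, they are continuous into $L^2(D)$ by
dominated convergence, and $V\ge q_0/2$. Existence therefore follows from
Lemma~\ref{MP}(c).

By Lemma~\ref{MP}(a), two solutions with the same initial law satisfy the
hypotheses of Theorem~\ref{stab} with $\eta=0$. So their laws agree at each
time $t\le T_*$. The processes shifted by $T_*$ are again solutions with a
common initial law. By induction the laws agree at each fixed time, and (E1)
completes the proof.
\end{proof}

Under \eqref{H}, let ${\mathcal L}$ be the generator of order $k-1$ of the
pair $(\sigma^2(w),-f(w))$. By Lemmas~\ref{tight} and \ref{MP}(a), the weak
solutions of \eqref{model} are the solutions of its martingale problem that
start at $u_0$.

\begin{proposition}\label{local}
Assume \eqref{H}. For every $w_*\in\X$ there are an open ball $O\subset\X$
centered at $w_*$, and a well posed martingale problem with a generator
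${\mathcal L}_*$, such that ${\mathcal L}_*\Phi={\mathcal L}\Phi$ on $O$ for
all $\Phi$.
\end{proposition}

\begin{proof}
We construct a pair \eqref{pair} that satisfies \eqref{small} with the
exponent $\gamma/2$ in place of $\gamma$. Proposition~\ref{aux} then applies.
Let $O$ be the ball of radius $\rho\in(0,1]$, where $\rho$ is chosen below.

\medskip
\textbullet\ {\tt The noise.}
Take $q_0=\inf\sigma^2$, $q_1=\sup\sigma^2$, and
\[
q(z)=\sigma^2(w_*(z)),\qquad
\varrho(z,x)=\sigma^2\big(w_*(z)+c_\rho(x-w_*(z))\big)-q(z).
\]
Then $V(w)=\sigma^2(w)$ for $w\in O$. We have
$\|\varrho(z,\cdot)\|_\infty\le C\rho^\gamma$ and
$[\varrho(z,\cdot)]_\gamma\le C$. By \eqref{interp},
$\|\varrho(z,\cdot)\|_{C^{\gamma/2}}\le C\rho^{\gamma/2}$. This is at most
$c_*$ once $\rho$ is small.

\medskip
\textbullet\ {\tt The drift for $k=1$.}
Take $\mu=0$, ${\sf m}(z,\cdot)=\delta_z$ and $F_{z,z'}(x,y)=-f(x)$.

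\medskip
\textbullet\ {\tt The drift for $k=2$.}
The order $k-1=k/2$ is excluded in Theorem~\ref{stab}, so we move a small
power of $A$ onto $f(w)$. Let $\nu=\beta\gamma/8$ and $\mu=1-\nu$. Let
$\xi^z$ be the diffusion with generator $\Delta$, started at $z$ and stopped
on $\partial D$. Define
\[
J(z,dz')=\frac{\nu}{\Gamma(1-\nu)}\int_0^\infty{\mathbb P}(\xi_s^z\in dz')\,
\frac{ds}{s^{1+\nu}},\qquad
{\sf m}(z,dz')=|z-z'|^{\beta\gamma/2}J(z,dz').
\]
Since $\E|\xi^z_s-z|^{\beta\gamma/2}\le C\min\{s,1\}^{2\nu}$, the masses
${\sf m}(z,\overline D)$ are bounded.

Let $R=\|w_*\|_{C^\beta}+1$ and $F_{z,z}=0$. For $r=|z-z'|>0$, put
\[
F_{z,z'}(x,y)=r^{-\beta\gamma/2}\big[f\big(x+r^\beta c_R(y)\big)-f(x)\big].
\]
Then $\|F_{z,z'}\|_\infty\le CR^\gamma r^{\beta\gamma/2}$ and
$[F_{z,z'}]_\gamma\le Cr^{-\beta\gamma/2}$. By \eqref{interp}, the norms
$\|F_{z,z'}\|_{C^{\gamma/2}}$ are bounded uniformly in $z$ and $z'$.

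Let $w\in O$. Then $|\la\omega_{z,z'},w\ra|\le R$, so the cutoff is inactive.
Moreover, $f(w)$ is $\beta\gamma$-H\"older continuous and vanishes on
$\partial D$, which gives $\E f(w(\xi_s^z))=(e^{-sA}f(w))(z)$. Therefore
\[
\begin{split}
B(w)(z)&=\int\big[f(w(z'))-f(w(z))\big]J(z,dz')\\
&=\frac{\nu}{\Gamma(1-\nu)}\int_0^\infty\big(e^{-sA}f(w)-f(w)\big)(z)\,\frac{ds}{s^{1+\nu}},
\end{split}
\]
and the integrals converge absolutely, uniformly in $z$. Pairing with an
eigenfunction gives $(B(w),\varepsilon_j)=-(f(w),A^\nu\varepsilon_j)$. Hence
$(B(w),A^\mu\varepsilon_j)=-(f(w),A\varepsilon_j)$, and the two generators
agree on $O$.
\end{proof}

\subsection{The model problem}
For a continuous field $u$, let $\zeta_R$ be the first time at which
$\|u(t)\|_\infty\ge R$.

\begin{theorem}\label{main}
Let $k\in\{1,2\}$ and $d<2k$.

{\rm(a)} Under \eqref{H}, problem \eqref{model} has a weak solution, and all
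weak solutions have the same law.

{\rm(b)} Let $f$ and $\sigma$ be locally H\"older continuous, with
$\sigma(x)>0$ for all $x\in\R$. For each $R>0$, all continuous adapted fields
that satisfy \eqref{mild} up to time $\zeta_R$ have the same law when stopped
at $\zeta_R$. In particular, weak solutions of \eqref{model} are unique in
law.
\end{theorem}

\begin{proof}
(a) Solutions of the martingale problem for ${\mathcal L}$ exist for every
initial law, by Lemma~\ref{MP}(c). In a ball $O$ given by
Proposition~\ref{local}, the stopped problems for ${\mathcal L}$ and
${\mathcal L}_*$ coincide. By (E2) they have a unique solution. Since $\X$ is
separable, countably many of these balls cover it. By (E3), the martingale
problem for ${\mathcal L}$ is well posed.

(b) The functions $f\circ c_R$ and $\sigma\circ c_R$ satisfy \eqref{H} with
some exponent. Up to time $\zeta_R$, the field $u$ agrees with an It\^o
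field, so its paths are continuous in $\X$. By \eqref{modes},
$u(\cdot\wedge\zeta_R)$ solves the stopped martingale problem for the
truncated coefficients in the open set $\{w:\|w\|_\infty<R\}$. By (a) and
(E2), its law is uniquely determined. For a weak solution we have
$\zeta_R\to\infty$ as $R\to\infty$, which gives the last claim.
\end{proof}

\begin{remark}
Part {\rm(b)} covers the Cahn--Hilliard nonlinearity $f(u)=u^3-u$ for
$d=1,2,3$, up to a possible explosion time. Excluding explosion is a separate
question about a priori bounds, which we do not treat; see \cite{CW,CH} for
Lipschitz $\sigma$.
\end{remark}

\section{Fully discrete approximations}\label{S5}

\subsection{The deterministic problem}
We need the following convergence properties of the linear method.

\begin{proposition}\label{det}
Let $T>0$. As $h,\tau\to0$,
\begin{gather}
\max_{t_m\le T}\|{\sf R}(\tau L_h)^mP_hu_0-S(t_m)u_0\|\to0,\label{d1}\\
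\int_0^T\|\Q(s)-S(s)\|_{\rm HS}^2\,ds\to0 .\label{d2}
\end{gather}
If $k=1$, or if $\tau^2\|L_h\|_\op\to0$, then also
\begin{equation}\label{d3}
\int_0^T\|A^{k-1}(\Q(s)-S(s))\|_\op\,ds\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $s>0$. We have $e^{-sL_h}P_h=K_h\psi(K_h)$ and $S(s)=K\psi(K)$, where
$\psi(x)=x^{-1}e^{-s/x}$ is continuous on $[0,\infty)$ with $\psi(0)=0$. By
\eqref{ritz} and the norm continuity of the functional calculus,
\begin{equation}\label{semi}
\|A^{k/2}(e^{-sL_h}P_h-S(s))\|_\op\to0 .
\end{equation}

Let $s\in(t_{m-1},t_m]$. For $0\le x\le2$ we have
$0\le{\sf R}(x)\le e^{-x}$ and $e^{-x}-{\sf R}(x)\le Cx^3$. For $x\ge2$ we
have $|{\sf R}(x)|\le e^{-2/x}$. It follows that
\begin{align}
|r_m(\lambda)-e^{-\lambda s}|&\le C\tau\lambda\,e^{-\lambda s/2}
&&\text{if }\tau\lambda\le2,\label{low}\\
|r_m(\lambda)|&\le\frac2{\tau\lambda}\exp\Big(-\frac{2t_{m-1}}{\tau^2\lambda}\Big)
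&&\text{if }\tau\lambda\ge2 .\label{high}
\end{align}
By \eqref{low} and \eqref{CNid},
$\sup_{\lambda>0}|r_m(\lambda)-e^{-\lambda s}|\to0$. Together with
\eqref{semi}, this shows that $\|\Q(s)-S(s)\|_\op\to0$ for each $s>0$. Bounded
convergence gives \eqref{d3} for $k=1$. It also shows that each term of
\[
\sum_j\int_0^T\|(\Q(s)-S(s))\varepsilon_j\|^2ds
\]
tends to zero. By \eqref{CNid} and \eqref{ritz}, the $j$-th term is at most
$2/\lambda_j$, which is summable. This proves \eqref{d2}.

Let $k=2$ and $\tau^2\|L_h\|_\op\to0$. By \eqref{low} and \eqref{high},
$\lambda^{1/2}|r_m(\lambda)-e^{-\lambda s}|\to0$ uniformly in
$\lambda\le\|L_h\|_\op$. Since $\|A\chi\|=\|L_h^{1/2}\chi\|$ on ${\sf S}_h$,
this and \eqref{semi} show that the integrand in \eqref{d3} tends to zero. By
\eqref{CNid} it is bounded by $Cs^{-1/2}$, and \eqref{d3} follows.

The operators in \eqref{d1} are contractions, so it suffices to take $u_0=Kv$
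with $v\in L^2(D)$. By \eqref{ritz}, we may replace $P_hKv$ by $K_hv$. For all
$\lambda>0$ we have
$|{\sf R}(\tau\lambda)^m-e^{-\lambda t_m}|\le C\tau\lambda$, so we may also
replace ${\sf R}(\tau L_h)^m$ by $e^{-t_mL_h}$. Finally,
$e^{-tL_h}K_h\to S(t)K$ in norm, uniformly for $t\le T$, because the
functions $x\mapsto xe^{-t/x}$ form a compact subset of $C([0,\|K\|_\op])$.
\end{proof}

\subsection{The stochastic problem}
Let $X_{h,\tau}$ be the It\^o field of order $k-1$ that starts at $u_0$, is
driven by the noise in \eqref{CN}, and has the coefficients $a=\sigma(U(t-))$
and $b=-f(U(t-))$. Induction on $m$ in \eqref{CN} shows that
\begin{equation}\label{err}
\begin{split}
U^m-X_{h,\tau}(t_m)={}&{\sf R}(\tau L_h)^mP_hu_0-S(t_m)u_0\\
&+\int_0^{t_m}\big[A^{k-1}(\Q-S)(t_m-s)\big]^*b(s)\,ds\\
&+\int_0^{t_m}(\Q-S)(t_m-s)\big[a(s)\,W(ds)\big].
\end{split}
\end{equation}

\begin{theorem}\label{conv}
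Assume \eqref{H}, and let $u$ be the solution of \eqref{model}. Let
$h,\tau\to0$. If $k=2$ and $f\ne0$, assume in addition that
$\tau^2\|L_h\|_\op\to0$. Then $X_{h,\tau}\to u$ in law in $C([0,\infty);\X)$,
and for every $T>0$
\begin{equation}\label{close}
\sup_{t\le T}\E\|U(t)-X_{h,\tau}(t)\|^2\to0 .
\end{equation}
Consequently $U\to u$ in law in $L^2((0,T)\times D)$, and
$(U(s_i))_{i\le n}\to(u(s_i))_{i\le n}$ in law in $L^2(D)^n$ for any times
$s_1,\dots,s_n$.
\end{theorem}

\begin{proof}
Multiplication by $a(s)$ has norm at most $\|\sigma\|_\infty$ on $L^2(D)$, and
$\|b(s)\|\le\|f\|_\infty$. Hence \eqref{err}, the It\^o isometry and
Proposition~\ref{det} give \eqref{close} at the nodes. Between the nodes we
use \eqref{incr} and the continuity of $S(\cdot)u_0$.

By \eqref{close} and \eqref{H}, the differences $a^2-\sigma^2(X_{h,\tau})$ and
$b+f(X_{h,\tau})$ tend to zero in $L^2(\Omega\times(0,T)\times D)$. The fields
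$X_{h,\tau}$ are tight by Lemma~\ref{tight}. By Lemma~\ref{MP}(b), every limit
point solves the martingale problem for ${\mathcal L}$. Theorem~\ref{main}
identifies its law with that of $u$. The remaining claims follow from
\eqref{close}.
\end{proof}

On quasi-uniform meshes $\|L_h\|_\op\le Ch^{-2k}$, so the extra condition for
$k=2$ holds when $\tau=o(h^2)$.

We turn to the weak order, in the setting of \cite{Z}. Let $k=2$, $d=1$,
$f=0$, $u_0=0$ and $\tau=T/M$. Let ${\sf S}_h\subset H^2(D)\cap H_0^1(D)$ be
the space of piecewise polynomials of degree at most $p\in\{2,3\}$ on a mesh
of maximal width $h$. Let $\dot H^r$ be the space with norm
$\|w\|_{\dot H^r}=\|A^{r/2}w\|$. Propositions 4.2 and 5.2 of \cite{Z} together
state that, for $\alpha_1,\alpha_2\in[0,1]$ and $w\in\dot H^2$,
\begin{equation}\label{zour}
\Big(\tau\sum_{m=1}^M\|(\Q(t_m)-S(t_m))w\|^2\Big)^{1/2}
\le C\Big(\tau^{\frac{\alpha_1}2}\|w\|_{\dot H^{2\alpha_1-2}}
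+h^{p\alpha_2}\|w\|_{\dot H^{3\alpha_2-2}}\Big),
\end{equation}
with $C$ independent of $h$ and $\tau$.

\begin{theorem}\label{rate}
In this setting, let $\gamma\in(0,1]$ and let $q>0$ be a constant. Let $c_*$
be given by \eqref{cstar} with $q_0=q_1=q$. Assume that $\sigma>0$ and
$\|\sigma^2-q\|_{C^\gamma}\le c_*$. Then, for every $\epsilon\in(0,\gamma)$,
there is a constant $C$, independent of $h$ and $\tau$, such that
\[
\max_{0\le m\le M}\big|\E\,g(\la\varphi,U^m\ra)-\E\,g(\la\varphi,u(t_m)\ra)\big|
\le C\,\|g\|_{C^\gamma}\big(\tau^{\frac38}+h^{\frac p2}\big)^{\gamma-\epsilon}
\]
for all $g\in C^\gamma(\R)$ and all $\varphi\in\M$ of total variation at most
one.
\end{theorem}

\begin{proof}
Since $c_*\le q/2$, hypothesis \eqref{H} holds. Write $X=X_{h,\tau}$ and
$e=(\tau^{3/8}+h^{p/2})^{1-\epsilon/\gamma}$. The kernels of $\Q(s)$ and
$S(s)$ are symmetric, so \eqref{err} gives
\[
\E|U^m(x)-X(t_m,x)|^2\le\|\sigma\|_\infty^2\int_0^T\|(\Q(s)-S(s))\delta_x\|^2ds .
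\]
The measures $\delta_x$ are bounded in $\dot H^{-r}$ for every $r>\frac12$.
Since ${\sf S}_h\subset\dot H^2$, the estimate \eqref{zour} extends by density
to $w=\delta_x$ whenever $\alpha_1<\frac34$ and $\alpha_2<\frac12$. Moreover,
\[
\sum_{m=1}^M\int_{t_{m-1}}^{t_m}\|(S(t_m)-S(s))\delta_x\|^2ds
\le C\sum_j\min\{\tau,\lambda_j^{-1}\}\le C\tau^{3/4}.
\]
By the It\^o isometry, the same sum over $j$ bounds
$\E|X(t,x)-X(t_m,x)|^2$ for $t\in[t_m,t_{m+1}]$, up to a constant. Choosing
$\alpha_1$ and $\alpha_2$ close to $\frac34$ and $\frac12$, we obtain
\begin{equation}\label{point}
\sup_{t\le T,\,x\in D}\E|U(t,x)-X(t,x)|\le Ce .
\end{equation}

Now apply Theorem~\ref{stab} to $X$ and $u$, with $\varrho=\sigma^2-q$,
$N_B=0$ and $\mu=0$. By \eqref{point} and Jensen's inequality,
$\eta\le Ce^\gamma$. Hence the laws of $X(t_m)$ and $u(t_m)$ are at
$\dist$-distance at most $Ce^\gamma$. Lemma~\ref{product}, with $\Psi=1$ of
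type $(0,1)$, $\psi=\varphi$ and $F=g$, gives
\[
\big|\E\,g(\la\varphi,X(t_m)\ra)-\E\,g(\la\varphi,u(t_m)\ra)\big|
\le C\|g\|_{C^\gamma}e^\gamma .
\]
By \eqref{point}, replacing $X(t_m)$ by $U^m$ changes the first expectation
by at most $C[g]_\gamma e^\gamma$. This completes the proof.
\end{proof}

\begin{remark}
The smallness condition in Theorem~\ref{rate} is there because the
localization of Section~\ref{S4} is not quantitative. Theorems~\ref{main} and
\ref{conv} do not need it.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACQ} R. Anton, D. Cohen and L. Quer-Sardanyons, \emph{A fully
discrete approximation of the one-dimensional stochastic heat equation},
arXiv:1711.08340.

\bibitem{AGK} L. Anzeletti, M. Gerencs\'er and H. Kremp, \emph{Overcoming the
spatial order barrier for nonlinear SPDEs with additive space-time white
noise}, arXiv:2608.28727.

\bibitem{ABGP} S. R. Athreya, R. F. Bass, M. Gordina and E. A. Perkins,
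\emph{Infinite dimensional stochastic differential equations of
Ornstein--Uhlenbeck type}, Stochastic Process. Appl. 116 (2006), 381--406.

\bibitem{AT} S. Athreya and R. Tribe, \emph{Uniqueness for a class of
one-dimensional stochastic PDEs using moment duality}, Ann. Probab. 28
(2000), 1711--1734.

\bibitem{BP09} R. F. Bass and E. A. Perkins, \emph{A new technique for
proving uniqueness for martingale problems}, Ast\'erisque 327 (2009), 47--53.

\bibitem{BP12} R. F. Bass and E. A. Perkins, \emph{On uniqueness in law for
parabolic SPDEs and infinite-dimensional SDEs}, Electron. J. Probab. 17
(2012), no. 36.

\bibitem{BDG} O. Butkovsky, K. Dareiotis and M. Gerencs\'er, \emph{Optimal
rate of convergence for approximations of SPDEs with non-regular drift},
arXiv:2110.06148.

\bibitem{CW} C. Cardon-Weber, \emph{Cahn--Hilliard stochastic equation:
existence of the solution and of its density}, Bernoulli 7 (2001), 777--816.

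\bibitem{CH} J. Cui and J. Hong, \emph{Wellposedness and regularity estimate
for stochastic Cahn--Hilliard equation with unbounded noise diffusion},
arXiv:1907.02249.

\bibitem{DG} A. M. Davie and J. G. Gaines, \emph{Convergence of numerical
schemes for the solution of parabolic stochastic partial differential
equations}, Math. Comp. 70 (2001), 121--134.

\bibitem{DGK} A. Djurdjevac, M. Gerencs\'er and H. Kremp, \emph{Higher order
convergence rate in probability for approximations of the stochastic Burgers
and Cahn--Hilliard equation}, arXiv:2611.15228.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes:
Characterization and Convergence}, Wiley, New York, 1986.

\bibitem{GHR} L. Gouden\`ege, E. M. Haress and A. Richard, \emph{Numerical
approximation of the stochastic heat equation with a distributional reaction
term}, arXiv:2405.08201.

\bibitem{Gy} I. Gy\"ongy, \emph{Lattice approximations for stochastic
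quasi-linear parabolic partial differential equations driven by space-time
white noise II}, Potential Anal. 11 (1999), 1--37.

\bibitem{Han} Y. Han, \emph{Exponential ergodicity of stochastic heat
equations with H\"older coefficients}, arXiv:2211.08242.

\bibitem{KS} A. Kulik and M. Scheutzow, \emph{Well-posedness, stability and
sensitivities for stochastic delay equations: a generalized coupling
approach}, Ann. Probab. 48 (2020), 3041--3076.

\bibitem{MiP} R. Mikulevi\v cius and E. Platen, \emph{Rate of convergence of
the Euler approximation for diffusion processes}, Math. Nachr. 151 (1991),
233--239.

\bibitem{MMP} C. Mueller, L. Mytnik and E. Perkins, \emph{Nonuniqueness for a
parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients},
Ann. Probab. 42 (2014), 2032--2112.

\bibitem{My} L. Mytnik, \emph{Weak uniqueness for the heat equation with
noise}, Ann. Probab. 26 (1998), 968--984.

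\bibitem{MP} L. Mytnik and E. Perkins, \emph{Pathwise uniqueness for
stochastic heat equations with H\"older continuous coefficients: the white
noise case}, Probab. Theory Related Fields 149 (2011), 1--96.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional
Diffusion Processes}, Springer, Berlin, 1979.

\bibitem{Walsh} J. B. Walsh, \emph{An introduction to stochastic partial
differential equations}, Lecture Notes in Math. 1180, Springer, Berlin, 1986,
265--439.

\bibitem{Zam} L. Zambotti, \emph{An analytic approach to existence and
uniqueness for martingale problems in infinite dimensions}, Probab. Theory
Related Fields 118 (2000), 147--168.

\bibitem{Z} G. E. Zouraris, \emph{Crank--Nicolson finite element
approximations for a linear stochastic fourth order equation with additive
space-time white noise}, arXiv preprint, July 2016.

\end{thebibliography}
\end{document}
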